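\documentclass{amsart}

\usepackage[margin=1.5in]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Unconditional Uniqueness of Ricci Expanders]{Unconditional Uniqueness of Ricci Expanders\\ on Cones of Small Angle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a conical expanding Ricci soliton with nonnegative sectional curvature is the only expanding gradient soliton asymptotic to its cone, provided that its Ricci curvature lies below an explicit bound which grows with the scalar curvature of the cone. Nothing is assumed about the curvature, topology or symmetry of the second soliton. This applies to an infinite dimensional family of K\"ahler cones of arbitrarily small angle.
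\end{abstract}
\maketitle

\section{Introduction}

An expanding gradient Ricci soliton, or \emph{expander}, is a complete connected Riemannian manifold $(M^n,g)$ with a function $f$ such that
\begin{equation}\label{eq:soliton}
\Ric+\tfrac12 g=\nabla^2 f .
\end{equation}
We always take $n\geq 3$ and normalize $f$ by $|\nabla f|^2+R=f$, where $R$ is the scalar curvature. An expander which is conical at infinity generates a Ricci flow coming out of its cone. It therefore describes one way in which the flow can resolve a conical singularity, and it is natural to ask whether it is the only way.

In general it is not. Angenent--Knopf \cite{AK} found cones with many expanders. Bamler--Chen--Conlon \cite{BCC} found a non-K\"ahler expander asymptotic to a K\"ahler cone. Deruelle--Ozuch--Schulze \cite{DOS} showed that an unstable expander gives rise to further flows out of the same cone.

Positively curved cones are expected to behave better. Chodosh \cite{Cho} and Chodosh--Fong \cite{CF} characterized the symmetric expanders of Bryant and Cao \cite{Cao} among expanders with positive sectional and bisectional curvature, respectively. Deruelle \cite{Der} proved that the cone over a simply connected manifold with $\Rm\geq 1$ has exactly one expander with nonnegative curvature operator. Recently, Flower--Lee--Schulze \cite{FLS} proved that two complete Ricci flows with nonnegative sectional curvature and $|\Rm|\leq C/t$ agree if they have the same initial metric space. Each of these results imposes a curvature condition on \emph{both} solutions. Since the initial cone is singular, there is no evident reason for a second solution to satisfy such a condition, or even to live on the same manifold.

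In this paper, we study the uniqueness problem with no condition on the second soliton. In dimension three it is settled by \cite{Der} together with the pinching result of Chan--Ma--Zhang \cite[Corollary 2.9]{CMZ}. In higher dimensions we know of no earlier result of this kind for a non-flat cone without symmetry. (For the steady Bryant soliton, see the recent work of Chan--Lai \cite{CL}.) We use the following notion of convergence to a cone.

\begin{definition}\label{defi:AC}
Let $(\Sigma,\gamma)$ be a closed Riemannian manifold and let $g_C=dr^2+r^2\gamma$. An expander $(M,g,f)$ is \emph{asymptotic to the cone over} $(\Sigma,\gamma)$ if the complement of a compact set in $M$ can be identified with $(r_0,\infty)\times\Sigma$ in such a way that
\[
2\nabla f=r\partial_r,\qquad |\nabla^k(g-g_C)|_{g_C}=O(r^{-2-k})\quad\text{for all }k\geq0 .
\]
\end{definition}

An expander has this form whenever its curvature decays quadratically with derivatives, see \cite[Theorem 3.8]{CDS}. Our main result is:

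\begin{theorem}\label{thm:main}
Let $(N^n,g_0,f_0)$ be an expander with nonnegative sectional curvature which is asymptotic to the cone over $(\Sigma,\gamma)$. Set $\kappa=\min_\Sigma R_\gamma-(n-1)(n-2)$, and suppose that $\Ric_{g_0}\leq\Lambda g_0$, where
\begin{equation}\label{eq:Lambda}
\Lambda=\max\Big\{\frac{3(n-2)}{16},\ \frac{3(n-4)}{32}+\frac{3\kappa}{64n}\Big\}.
\end{equation}
Then every expander asymptotic to this cone is isometric to $(N,g_0,f_0)$.
\end{theorem}

The term containing $\kappa$ allows the curvature of $N$ to be arbitrarily large. To illustrate this, let $\omega_{FS}$ be the Fubini--Study metric on $\CP^{m-1}$ with holomorphic sectional curvature $4$, and let $\omega=\omega_{FS}+\frac i2\partial\bar\partial\phi$ be another K\"ahler metric. For $\alpha\in(0,1)$, denote by $C(\omega,\alpha)$ the K\"ahler cone on $\C^m$ with radius function $r^2=(|z|^2e^{\phi})^\alpha$. It has cone angle $2\pi\alpha$ and transverse metric $\alpha\omega$. We call it \emph{positively curved} if its curvature operator is positive on transverse real $(1,1)$-forms. This holds for all small $\alpha$ if $\omega$ has positive curvature operator on real $(1,1)$-forms. Conlon--Deruelle \cite[Theorems A and E]{CD} showed that a positively curved $C(\omega,\alpha)$ is the asymptotic cone of a K\"ahler expander on $\C^m$ with nonnegative curvature operator and with $2\nabla f_0=r\partial_r$.

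\begin{corollary}\label{cor:kahler}
Let $m\geq7$ and suppose that $\omega$ has scalar curvature at least $64m/3$. For every $\alpha$ such that $C(\omega,\alpha)$ is positively curved, the soliton of Conlon--Deruelle is the only expander asymptotic to $C(\omega,\alpha)$. In particular, every such expander is K\"ahler and is diffeomorphic to $\R^{2m}$.
\end{corollary}

The mean scalar curvature of $\omega$ is $4m(m-1)$. The hypothesis thus asks only that the minimum be at least $\frac{16}{3(m-1)}$ times the mean. These cones need not have any symmetry beyond their Reeb flow. As $\alpha\to0$, their volume ratio $\alpha^m$ tends to zero and the curvature of their expanders tends to infinity.

We are not able to remove the bound \eqref{eq:Lambda}, and the uniqueness problem for an arbitrary nonnegatively curved expander remains open. Without the bound, we prove that the nonnegatively curved expander is the smallest one. Here the two cones may even be different.

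\begin{theorem}\label{thm:comparison}
Let $(M^n,g,f)$ and $(N^n,g_0,f_0)$ be expanders asymptotic to the cones over $(\Sigma,\gamma)$ and $(\Sigma_0,\gamma_0)$, and suppose that $N$ has nonnegative sectional curvature. Let $\sigma:\Sigma\to\Sigma_0$ be a smooth $1$-Lipschitz map of nonzero degree (modulo $2$, if $M$ is not orientable). Then there is a smooth surjective $1$-Lipschitz map $u:M\to N$ with $f\leq f_0\circ u$. In particular
\[
\min_M f\leq\max_N R_{g_0},
\]
and equality holds only if $u$ is an isometry.
\end{theorem}

The map $u$ is a self-similar solution of the harmonic map heat flow coupled to the two Ricci flows. The fact that this flow keeps maps $1$-Lipschitz when the target is nonnegatively curved is known, see Bamler--Brendle \cite{BB}, Lee--Tam \cite{LT} and \cite{FLS}. In \cite{FLS}, the resulting map is shown to be an isometry by a comparison of volumes, in a setting where both flows are nonnegatively curved.

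Our main task is to show that $u$ is an isometry with no information on the curvature of $M$. The tensor $h=g-u^*g_0$ is nonnegative and superharmonic for the drift Laplacian of $M$, and its weighted divergence is exact. We prove an integral inequality for all such tensors (Proposition \ref{prop:key}), in which $M$ enters only through the first eigenvalue $\mu$ of the drift Laplacian. As in the Harnack inequalities of Hamilton \cite{Ham} and Chow--Hamilton \cite{CH}, the proof minimizes a quadratic expression over tangent vectors and then prescribes the derivative of the minimizer. The inequality forces $h=0$ once $\mu\geq1+\frac83\Lambda$. Finally, $\mu$ can be bounded from below in terms of the cone alone.

The paper is organized as follows. Section \ref{sec:prelim} contains background material and the lower bound for $\mu$. In Section \ref{sec:map}, we construct $u$ and prove Theorem \ref{thm:comparison}. In Section \ref{sec:asymp}, we show that $h$ has Gaussian decay when the two cones agree. The integral inequality is proved in Section \ref{sec:ineq}, and Theorem \ref{thm:main} and Corollary \ref{cor:kahler} are deduced in Section \ref{sec:proof}. We close with some remarks on the hypotheses in Section \ref{sec:further}.

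\section{Preliminaries}\label{sec:prelim}

Throughout, $(M,g,f)$ is an expander asymptotic to the cone over $(\Sigma,\gamma)$. We write $\Delta_f=\Delta+\nabla_{\nabla f}$ for the drift Laplacian, acting on functions and tensors. For a $1$-form or symmetric $2$-tensor $k$, we set $\Div_fk=\Div k+k(\nabla f)$. The space $L^2$, and all integrals, are taken with respect to the measure $e^f d\mathrm{vol}_g$, for which $\Delta_f$ is self-adjoint.

\subsection{Soliton identities}
Let $V=f+\frac n2$. The following are standard consequences of \eqref{eq:soliton}:
\begin{gather}
\Delta f=R+\tfrac n2,\qquad \Delta_fV=V,\qquad \Delta_fR=-R-2|\Ric|^2,\label{eq:ids}\\
\Delta_f e^{-\theta f}=-\theta\big(R+\tfrac n2+(1-\theta)|\nabla f|^2\big)e^{-\theta f},\label{eq:exp}\\
\Delta_f\,d\varphi=d\Delta_f\varphi-\tfrac12d\varphi\quad\text{for every function }\varphi.\label{eq:commute}
\end{gather}
By Definition \ref{defi:AC}, $M$ has bounded geometry, $f=\frac{r^2}4+O(1)$, and $r^2R$ converges uniformly to $R_\gamma-(n-1)(n-2)$. In particular $V$ is proper, and $V>0$ by the strong maximum principle. We will repeatedly use the following decay lemma.

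\begin{lemma}\label{lem:decay}
Let $c\in\R$ and $\theta\in(0,1)$. Suppose that $F$ is smooth, that $F_+=o(V^{-c})$, and that $\Delta_fF+cF\geq-Ce^{-\theta f}$ outside a compact set. Then $F\leq C'e^{-\theta f}$ for some constant $C'$.
\end{lemma}
\begin{proof}
By \eqref{eq:ids}, we have $(\Delta_f+c)V^{-c}=O(V^{-c-1})$ and
\[
(\Delta_f+c)V^{-c-1}=-V^{-c-1}+O(V^{-c-2}).
\]
Hence, for a large constant $b$, the function $w=V^{-c}+bV^{-c-1}$ satisfies $(\Delta_f+c)w<0$ outside a compact set. By \eqref{eq:exp}, we may enlarge this set so that also $(\Delta_f+c)e^{-\theta f}\leq-e^{-\theta f}$ outside it. Choose $C'\geq C$ such that $G=F-C'e^{-\theta f}\leq 0$ on the compact set. Outside it $(\Delta_f+c)G\geq0$, so $G/w$ has no positive maximum. Since $\limsup G/w\leq0$ at infinity, we get $G\leq0$.
\end{proof}

\subsection{Scalar curvature and the first eigenvalue}
As in the introduction, let $\kappa=\min_\Sigma R_\gamma-(n-1)(n-2)$. The first assertion of the next lemma is due to Chan \cite{Chan}. We include a short proof.

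\begin{lemma}\label{lem:scalar}
If $\kappa\geq0$, then $R\geq0$ and $f\geq\frac{\kappa}{2n}$ on $M$.
\end{lemma}
\begin{proof}
The function $F=-R$ satisfies $\Delta_fF+F\geq\frac2nF^2$ and $F_+=o(V^{-1})$. By Lemma \ref{lem:decay}, $F_+=O(e^{-\theta f})$ for every $\theta<1$. Now fix $\theta=\frac2n<1$ and set $P=e^{\theta f}F$. Then $P_+\to0$ at infinity, and \eqref{eq:exp} gives
\[
\Delta_fP-2\theta\langle\nabla f,\nabla P\rangle\geq\theta(1-\theta)|\nabla f|^2P .
\]
The strong maximum principle rules out a positive maximum of $P$. Thus $R\geq0$, and so $f\geq0$.

Suppose now that $\kappa>0$. Then $R>0$, by the strong maximum principle. Fix $c\in(0,\frac\kappa4)$. Since $\liminf VR=\frac\kappa4$ at infinity, we have $(V+b)R\geq c$ on $M$ for all large $b$. Let $b$ be the smallest number with this property. Then $V+b>0$, and $R$ touches $w=c/(V+b)$ from above at some point. At this point
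\[
-w-\tfrac2nw^2\geq\Delta_fR\geq\Delta_fw\geq-\frac{V}{V+b}\,w ,
\]
which says that $b\leq-\frac{2c}n$. Letting $c\to\frac\kappa4$, we obtain $(V-\frac\kappa{2n})R\geq\frac\kappa4$ on $M$. At a minimum point of $f$ we have $R=f$, and the inequality becomes $(f-\frac\kappa{2n})(f+\frac n2)\geq0$.
\end{proof}

\begin{lemma}\label{lem:gap}
The bottom $\mu$ of the spectrum of $-\Delta_f$ is an eigenvalue, with a positive eigenfunction $\rho$ such that $\rho,|\nabla\rho|\in L^2$. If $\kappa\geq0$, then
\[
\mu\geq\max\Big\{\frac n2,\ \frac n4+\frac\kappa{8n}\Big\}.
\]
\end{lemma}
\begin{proof}
Multiplication by $e^{f/2}$ conjugates $-\Delta_f$ to the operator $-\Delta+\frac14(f+R+n)$ on the unweighted $L^2$ space. The potential is proper, which gives the first assertion. When $\kappa\geq0$, the potential is at least $\frac n4+\frac\kappa{8n}$ by Lemma \ref{lem:scalar}. Moreover, the positive function $e^{-f}$ satisfies $-\Delta_fe^{-f}\geq\frac n2e^{-f}$ by \eqref{eq:exp}, so $\mu\geq\frac n2$.
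\end{proof}

We record how $\rho$ will be used. If $F,G\in L^2$ are smooth, then
\begin{equation}\label{eq:pair}
\Delta_fF+\mu F\geq G\quad\Longrightarrow\quad\int\rho\,G\leq0 .
\end{equation}
Indeed, let $\chi=\eta(f/L)$, where $\eta$ is a standard cutoff function. Then
\[
\int\chi\rho\,G\leq\int F\big(2\langle\nabla\chi,\nabla\rho\rangle+\rho\,\Delta_f\chi\big).
\]
The right hand side tends to zero as $L\to\infty$, because $\nabla\chi$ and $\Delta_f\chi$ are uniformly bounded and supported in $\{f\geq L\}$. Applying \eqref{eq:pair} to $\pm F$, we also see that $\int\rho\,\Delta_fF=-\mu\int\rho F$ whenever $F,\Delta_fF\in L^2$.

\subsection{Nonnegatively curved expanders}\label{sec:N}
Let $(N,g_0,f_0)$ be an expander with nonnegative sectional curvature, asymptotic to the cone over $(\Sigma_0,\gamma_0)$. Then $\gamma_0$ has sectional curvature at least $1$. Since $\nabla^2f_0\geq\frac12g_0$, the potential has a unique critical point $p$, and $N$ is diffeomorphic to $\R^n$. The identity $\nabla R_{g_0}=-2\Ric_{g_0}(\nabla f_0)$ shows that
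\begin{equation}\label{eq:tip}
\max_NR_{g_0}=R_{g_0}(p)=f_0(p).
\end{equation}
The flow of $\nabla f_0$ extends the coordinates of Definition \ref{defi:AC} to an identification of $N\setminus\{p\}$ with $(0,\infty)\times\Sigma_0$. Let $\delta_\lambda(r,x)=(\lambda r,x)$. As $\mathcal L_{r\partial_r}g_0=4\nabla^2f_0\geq2g_0$, the metrics $\lambda^{-2}\delta_\lambda^*g_0$ are nondecreasing in $\lambda$. Letting $\lambda\to\infty$, we find
\begin{equation}\label{eq:belowcone}
g_0\leq dr^2+r^2\gamma_0\quad\text{on }N\setminus\{p\}.
\end{equation}

\section{A Distance Non-increasing Map}\label{sec:map}

In this section $M$, $N$ and $\sigma$ are as in Theorem \ref{thm:comparison}. For a map $u:M\to N$, we write $\Delta_fu=\tr\nabla du+du(\nabla f)$. At a given point, we choose orthonormal bases $e_i$ and $\eps_i$ such that $du(e_i)=a_i\eps_i$, with $a_1\geq\dots\geq a_n\geq0$. The curvature tensor $R_0$ of $g_0$ is normalized so that $\langle R_0(X,Y)Y,X\rangle\geq0$.

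\begin{proposition}\label{prop:map}
There is a smooth map $u:M\to N$ with
\begin{equation}\label{eq:harm}
\Delta_fu=\nabla f_0\circ u,\qquad u^*g_0\leq g,
\end{equation}
such that the distance from $u(r,x)$ to $(r,\sigma(x))$ is bounded as $r\to\infty$.
\end{proposition}
\begin{proof}
We first construct a $1$-Lipschitz map by collapsing a large compact set. Choose $L>r_0$ so that $g_C\leq(1+L^2r^{-2})g$ for $r\geq L$, and let $\ell(r)=(r-L)^2/r$. Set $\tilde u(r,x)=(\ell(r),\sigma(x))$ for $r>L$, and let $\tilde u=p$ on the rest of $M$. Both $\ell'$ and $\ell/r$ lie between $0$ and $1-L^2r^{-2}$. Thus \eqref{eq:belowcone} gives
\[
\tilde u^*g_0\leq(1-L^2r^{-2})^2g_C\leq(1-L^2r^{-2})\,g\qquad\text{for }r>L .
\]
In particular, $\tilde u^*g_0\leq\frac1{16}g$ on the preimage of a small ball $B$ around $p$. Let $\pi:N\to N$ be a smooth $4$-Lipschitz map which equals $p$ near $p$ and is the identity outside $B$. Then $u_0=\pi\circ\tilde u$ is smooth and $1$-Lipschitz, and all covariant derivatives of $du_0$ are bounded. For large $r$,
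\[
du_0(\nabla f)-\nabla f_0\circ u_0=\tfrac12(r\ell'-\ell)\,\partial_r=(L-L^2/r)\,\partial_r .
\]
Hence $\Delta_fu_0-\nabla f_0\circ u_0$ is bounded.

We now solve
\begin{equation}\label{eq:flow}
\partial_su=\Delta_fu-\nabla f_0\circ u,\qquad u|_{s=0}=u_0 .
\end{equation}
After composing with the flows of $\nabla f$ and $\nabla f_0$, this is the harmonic map heat flow between the two self-similar Ricci flows, for times $t=e^s\geq1$. Both Ricci flows have bounded geometry on compact time intervals. By standard parabolic theory, there is a smooth solution for which $du$ and its covariant derivatives are bounded on compact time intervals, and it can be continued as long as $|du|$ stays bounded. Since $\Delta_fV^k\leq C_kV^k$, the barriers $\eps e^{As}V^k$ show that the maximum principle for $\partial_s-\Delta_f$ holds for functions of polynomial growth.

The Bochner formula and \eqref{eq:soliton} on $M$ give, for any map $u$,
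\[
(\Delta_fdu)(Y)=\nabla_Y\Delta_fu-\tfrac12du(Y)-\sum_ia_i^2R_0(du(Y),\eps_i)\eps_i .
\]
Combining this with \eqref{eq:flow} and with $\nabla^2f_0=\Ric_{g_0}+\frac12g_0$, we obtain
\begin{equation}\label{eq:bochner}
(\nabla_s-\Delta_f)\,du\,(Y)=\sum_i(a_i^2-1)\,R_0(du(Y),\eps_i)\eps_i .
\end{equation}
Note that the curvature of $M$ does not appear. Take $Y=e_1$, extended by radial parallel transport. Wherever $a_1>1$, we get
\[
(\partial_s-\Delta_f)a_1^2\leq2a_1^2\,(a_1^2-1)\Ric_{g_0}(\eps_1,\eps_1)
\]
in the barrier sense. The maximum principle gives $a_1\leq1$. Consequently the solution exists for all $s\geq0$.

The velocity $W=\partial_su$ grows at most linearly on compact time intervals, and it satisfies
\[
(\nabla_s-\Delta_f)W=\sum_ia_i^2R_0(W,\eps_i)\eps_i-\Ric_{g_0}(W)-\tfrac12W .
\]
Since $a_i\leq1$ and the sectional curvature is nonnegative, $(\partial_s-\Delta_f)|W|^2\leq-|W|^2$. As $W$ is bounded at $s=0$, it follows that $|W|\leq Ce^{-s/2}$ on $M$. Thus the flow converges uniformly to a map at bounded distance from $u_0$. By the gradient bound and interior estimates, the convergence is locally smooth, and the limit satisfies \eqref{eq:harm}.
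\end{proof}

From now on $u$ denotes this map, and we set
\[
h=g-u^*g_0\geq0,\qquad H=\tr h=\sum_i(1-a_i^2),\qquad\psi=f_0\circ u-f .
\]
The last assertion of Proposition \ref{prop:map} shows that $\psi=O(r)$.

\begin{lemma}\label{lem:system}
Let $T=\sum_i(1-a_i^2)\nabla^2f_0(\eps_i,\eps_i)$. Then
\begin{gather}
(\Delta_fh)(Y,Y)=-2|\nabla du(\cdot,Y)|^2-2\sum_i(1-a_i^2)\langle R_0(du(Y),\eps_i)\eps_i,du(Y)\rangle,\label{eq:super}\\
\Div_fh=d\big(\tfrac12H-\psi\big),\label{eq:div}\\
\psi-\Delta_f\psi=T.\label{eq:psi}
\end{gather}
In particular $\Delta_fh\leq0$. If $\Ric_{g_0}\leq\Lambda g_0$, then $\frac12H\leq T\leq(\Lambda+\frac12)H$.
\end{lemma}
\begin{proof}
Equation \eqref{eq:super} follows from the stationary case of \eqref{eq:bochner}. Next,
\[
\Div_f(u^*g_0)=\langle\Delta_fu,du\rangle+\tfrac12d|du|^2=d(f_0\circ u)-\tfrac12dH,
\]
while $\Div_fg=df$. This proves \eqref{eq:div}. Finally, by \eqref{eq:harm} and \eqref{eq:ids} on $N$,
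\[
\Delta_f(f_0\circ u)=\sum_ia_i^2\nabla^2f_0(\eps_i,\eps_i)+|\nabla f_0|^2\circ u=f_0\circ u+\tfrac n2-T .
\]
Subtracting $\Delta_ff=f+\frac n2$ gives \eqref{eq:psi}. The bounds on $T$ follow from \eqref{eq:soliton} on $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comparison}]
For $\eps>0$, the function $\psi+\eps V$ tends to infinity and satisfies $(1-\Delta_f)(\psi+\eps V)=T\geq0$. It is therefore nonnegative, and so $\psi\geq0$.

Suppose that $u$ omits a point $y\in N$. For large $r_1$, the restriction of $u$ to $\{r=r_1\}$ is homotopic in $N\setminus\{y\}\simeq S^{n-1}$ to the map $x\mapsto(r_1,\sigma(x))$, which has nonzero degree. This is impossible, because $\{r=r_1\}$ bounds a compact domain in $M$. Thus $u$ is surjective.

Choose $q\in M$ with $u(q)=p$. By \eqref{eq:tip}, $f(q)\leq f_0(p)=\max R_{g_0}$. If equality holds, then $\psi(q)=0$, and the strong maximum principle gives $\psi\equiv0$. Hence $T\equiv0$ and $h\equiv0$. So $u$ is a local isometry from a complete manifold to a simply connected one, and is therefore an isometry.
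\end{proof}

\section{Refined Asymptotics}\label{sec:asymp}

We now assume that $M$ and $N$ are asymptotic to the same cone, and we take $\sigma$ to be the identity.

\begin{lemma}\label{lem:gauss}
For every $\theta<1$, we have $|h|+|\psi|=O(e^{-\theta f})$.
\end{lemma}
\begin{proof}
We first show that $|h|=O(r^{-1})$. For small $t>0$, consider on the annulus $\{\frac12<r<2\}$ of the cone
\[
g_t=t\,\delta_{1/\sqrt t}^*\,g,\qquad g_{0,t}=t\,\delta_{1/\sqrt t}^*\,g_0,\qquad U_t=\delta_{\sqrt t}\circ u\circ\delta_{1/\sqrt t}.
\]
On compact subsets of the cone, both metrics equal $g_C+O(t)$ in every $C^k$. By \eqref{eq:harm}, $U_t$ is $1$-Lipschitz and solves the harmonic map heat flow from $g_t$ to $g_{0,t}$. Moreover, its distance from the identity is $O(\sqrt t)$. Thus, in a coordinate ball of fixed size around any point $x_0$ with $r=1$, the difference $Z=U_t-\mathrm{id}$ satisfies
\[
|\partial_tZ-g_t^{ij}\partial_i\partial_jZ|\leq C,\qquad|Z|\leq C\sqrt t .
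\]
Comparison with $C(t+|x-x_1|^2)$, for $x_1$ near $x_0$, shows that $|Z|\leq Ct$ near $x_0$. The interior gradient estimate on parabolic cylinders of radius $\frac12\sqrt t$ then gives $|\partial Z|\leq C\sqrt t$ at $x_0$. Hence $g_t-U_t^*g_{0,t}=O(\sqrt t)$ on $\{r=1\}$. After rescaling, this is the claim.

Outside a compact set, $u$ is therefore a local diffeomorphism. There $\nabla du$ is the image under $du$ of the difference of the Levi-Civita connections of $g-h$ and $g$, so $|\nabla du|\leq C|\nabla h|$. Since the curvature of $N$ decays quadratically, \eqref{eq:super} yields
\[
|\Delta_fh|\leq C|\nabla h|^2+Cr^{-2}H .
\]
Let $F=H+A|h|^2$, where $A$ is a large constant. Using $|h|\to0$, we find
\[
\Delta_fF\geq2A|\nabla h|^2-(\sqrt n+2A|h|)\,|\Delta_fh|\geq-\tfrac14F
\]
outside a compact set. As $F=O(r^{-1})=o(V^{-1/4})$, Lemma \ref{lem:decay} with $c=\frac14$ gives $|h|\leq H\leq F=O(e^{-\theta f})$. It follows that $T=O(e^{-\theta f})$. Since $0\leq\psi=o(V)$, we may now apply Lemma \ref{lem:decay} with $c=-1$ to \eqref{eq:psi}.
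\end{proof}

\section{An Inequality for Superharmonic Tensors}\label{sec:ineq}

This section concerns $M$ alone. We begin with a pointwise computation, which we will apply to a positive definite perturbation of $h$.

\begin{lemma}\label{lem:schur}
Let $k$ be a positive definite symmetric $2$-tensor with $\Delta_fk\leq0$, and let $\beta$ be a $1$-form with $\Delta_f\beta+\frac\mu2\beta=-2\Div_fk$. Then $Q=k^{-1}(\beta,\beta)$ satisfies
\[
\Delta_fQ+\mu Q\geq-2\tr k-4\Div_f\beta .
\]
\end{lemma}
\begin{proof}
For any vector field $Y$, the function $E=k(Y,Y)+2\beta(Y)$ satisfies $E\geq-Q$. Equality holds exactly where $k(Y)+\beta=0$, and at such points $\beta(Y)=-Q$. Fix $x\in M$, and choose $Y$ so that
\[
k(Y)+\beta=0\quad\text{and}\quad\nabla Y=\mathrm{Id}\quad\text{at }x .
\]
Then $E+Q$ has a minimum at $x$, so $\Delta_fQ\geq-\Delta_fE$ there. At $x$ we compute
\begin{align*}
\Delta E&=(\Delta k)(Y,Y)+4(\Div k)(Y)+2\tr k\\
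&\qquad+2(\Delta\beta)(Y)+4\Div\beta+2(k(Y)+\beta)(\Delta Y),\\
\nabla_{\nabla f}E&=(\nabla_{\nabla f}k)(Y,Y)+2(\nabla_{\nabla f}\beta)(Y)+2(k(Y)+\beta)(\nabla f).
\end{align*}
The last term in each formula vanishes. We add the two formulas, and we also add the vanishing quantity $4(k(Y)+\beta)(\nabla f)$, which turns both divergences into weighted divergences. This gives
\begin{align*}
\Delta_fE&=(\Delta_fk)(Y,Y)+2\big(\Delta_f\beta+2\Div_fk\big)(Y)+2\tr k+4\Div_f\beta\\
&\leq\mu Q+2\tr k+4\Div_f\beta,
\end{align*}
as required.
\end{proof}

The next proposition is the key step in the proof of Theorem \ref{thm:main}. Recall that $\mu$ and $\rho$ were defined in Lemma \ref{lem:gap}.

\begin{proposition}\label{prop:key}
Assume that $R\geq0$. Let $h$ be a smooth symmetric $2$-tensor and $v$ a smooth function on $M$ such that
\[
h\geq0,\qquad\Delta_fh\leq0,\qquad\Div_fh=dv,
\]
and $|h|+|v|=O(e^{-\theta f})$ for every $\theta<1$. Then
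\[
8\mu\int\rho\,v\leq(\mu+1)\int\rho\,\tr h .
\]
\end{proposition}
\begin{proof}
We have $v\in L^2$, and $\frac{\mu-1}2$ lies below the spectrum of $-\Delta_f$. So there is a smooth solution $\varphi\in L^2$ of
\begin{equation}\label{eq:phi}
\Delta_f\varphi+\tfrac{\mu-1}2\varphi=-2v .
\end{equation}
On balls of radius $r^{-1}$ the oscillation of $f$ is bounded, and after rescaling, \eqref{eq:phi} has bounded coefficients. Interior estimates on these balls give $|\varphi|=O(r^{n/2}e^{-f/2})$. Lemma \ref{lem:decay}, applied to $\pm\varphi$, improves this to $|\varphi|=O(e^{-\theta f})$ for every $\theta<1$. The interior gradient estimate then gives $|d\varphi|=O(e^{-\theta f})$ for every $\theta<1$.

For $\eps>0$, let $k=h+\eps e^{-f}g$. We have $\Div_f(e^{-f}g)=0$, and $\Delta_fe^{-f}\leq0$ by \eqref{eq:exp}. Thus $k$ is positive definite, $\Delta_fk\leq0$ and $\Div_fk=dv$. By \eqref{eq:commute} and \eqref{eq:phi}, the $1$-form $\beta=d\varphi$ satisfies
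\[
\Delta_f\beta+\tfrac\mu2\beta=-2\,dv=-2\Div_fk .
\]
Lemma \ref{lem:schur} therefore applies, and $Q=k^{-1}(d\varphi,d\varphi)$ satisfies
\[
\Delta_fQ+\mu Q\geq-2\tr k-4\Delta_f\varphi .
\]
Since $0\leq Q\leq\eps^{-1}e^f|d\varphi|^2$, we have $Q=O(e^{-\theta f})$ for every $\theta<1$. In particular $Q\in L^2$. The functions $\tr k$ and $\Delta_f\varphi$ are also in $L^2$, so \eqref{eq:pair} yields
\[
\int\rho\,\tr k\geq-2\int\rho\,\Delta_f\varphi=2\mu\int\rho\,\varphi .
\]
On the other hand, integrating \eqref{eq:phi} against $\rho$ gives $(\mu+1)\int\rho\varphi=4\int\rho v$. The proposition follows by letting $\eps\to0$.
\end{proof}

\section{Proof of the Main Results}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $(M,g,f)$ be any expander asymptotic to the cone of $N$. Since $\gamma$ has sectional curvature at least $1$, we have $\kappa\geq0$. Lemmas \ref{lem:scalar} and \ref{lem:gap} show that $R\geq0$ on $M$ and, by the definition \eqref{eq:Lambda} of $\Lambda$, that
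\begin{equation}\label{eq:mu}
\mu\geq1+\tfrac83\Lambda>1 .
\end{equation}

Let $u:M\to N$ be the map of Proposition \ref{prop:map}, with $\sigma$ the identity. By Lemmas \ref{lem:system} and \ref{lem:gauss}, we may apply Proposition \ref{prop:key} to $h=g-u^*g_0$ and $v=\frac12H-\psi$. After rearranging, this gives
\[
(3\mu-1)\int\rho H\leq8\mu\int\rho\,\psi .
\]
Integrating \eqref{eq:psi} against $\rho$, we also have
\[
(\mu+1)\int\rho\,\psi=\int\rho\,T\leq\big(\Lambda+\tfrac12\big)\int\rho H .
\]
Suppose that $h\not\equiv0$. Then $\int\rho H>0$, and the last two inequalities imply $(3\mu-1)(\mu+1)\leq8\mu\Lambda+4\mu$, that is,
\begin{equation}\label{eq:final}
(3\mu+1)(\mu-1)\leq8\mu\Lambda .
\end{equation}
Since $\mu>1$, it follows that $3(\mu-1)<8\Lambda$, which contradicts \eqref{eq:mu}.

Thus $h\equiv0$, and so $\psi\equiv0$. The map $u$ is a local isometry from a complete manifold to a simply connected one. Hence it is an isometry, and $f=f_0\circ u$.
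\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:kahler}]
Let $(N,g_0,f_0)$ be the K\"ahler expander of Conlon--Deruelle, which has nonnegative sectional curvature. The field $X=\nabla f_0$ is $\frac1{2\alpha}$ times the Euler field of $\C^m$. At the origin we therefore have $\nabla^2f_0=\frac1{2\alpha}g_0$, or equivalently
\[
\Ric_{g_0}=\tfrac12(\alpha^{-1}-1)\,g_0 .
\]
The field $JX$ is Killing, and $\nabla JX=J(\Ric_{g_0}+\frac12)$. The identity $\nabla_X(\nabla JX)=R_0(X,JX)$ for Killing fields then gives
\[
(\nabla_X\Ric_{g_0})(Y,Y)=-\langle R_0(X,JX)JY,Y\rangle\leq0,
\]
because the bisectional curvature is nonnegative. So the largest eigenvalue of $\Ric_{g_0}$ does not increase along the flow lines of $X$, all of which emanate from the origin. Hence $\Ric_{g_0}\leq\frac12(\alpha^{-1}-1)g_0$ on all of $N$.

The scalar curvature of $C(\omega,\alpha)$ is $r^{-2}(\alpha^{-1}R_\omega-4m(m-1))$. By assumption, therefore, $\kappa\geq\frac{64m}{3\alpha}-4m(m-1)$. With $n=2m$, the constant in \eqref{eq:Lambda} satisfies
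\[
\Lambda\geq\frac{3(m-2)}{16}+\frac{3\kappa}{128m}\geq\frac1{2\alpha}+\frac{3(m-3)}{32}>\frac12(\alpha^{-1}-1).
\]
Thus Theorem \ref{thm:main} applies.
\end{proof}

\section{Further discussion}\label{sec:further}

The argument gives some information even when \eqref{eq:Lambda} fails. Let $N$ be any asymptotically conical expander with nonnegative sectional curvature, let $\Lambda_0$ be the supremum of its Ricci curvature, and suppose that $M$ is a different expander with the same cone. Theorem \ref{thm:comparison} shows that $M$ admits a $1$-Lipschitz map onto $N$ and that $\min f<\max R_{g_0}$. The proof of \eqref{eq:final} shows that the first eigenvalue of $M$ is less than $1+\frac83\Lambda_0$. We do not know whether such an $M$ can exist. Our method compares the largest Ricci eigenvalue of $N$ with a quantity on the scale of the scalar curvature, so it says nothing when $N$ is highly curved and its curvature is concentrated in only a few directions.

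The smoothness of $N$ cannot be dropped. For $k>m$, the flat orbifold $\C^m/\mathbb Z_k$ and one of the expanders on $\mathcal O(-k)$ constructed by Feldman--Ilmanen--Knopf \cite{FIK} are asymptotic to the same cone. Finally, we have considered only gradient solitons as competitors. It would be interesting to know whether the cones of Corollary \ref{cor:kahler} admit any Ricci flow other than the self-similar one.

\end{document}
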